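\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mhat}{\widehat{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\scA}{\mathscr A}
\newcommand{\scF}{\mathscr F}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\bl}{\mathbf l}
\newcommand{\OC}{\mathrm{OC}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ann}{\mathrm{ann}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{intthm}{Theorem}
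\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcor}[intthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Reconstructing Gromov--Witten theory from Fukaya algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirschi and Hugtenburg associate an open-closed Deligne--Mumford field theory to a weakly unobstructed Lagrangian $L\subset X$. We construct a strict finite-dimensional model of it. When the open-closed map is an isomorphism, we show that this model is determined by the cyclic Fukaya algebra and the cyclic open-closed map. These data therefore determine the Gromov--Witten classes of $X$ in every genus. When the open-closed map only reaches a summand of quantum cohomology, an explicit Givental transformation splits off a corresponding summand of the Gromov--Witten theory, which is again determined by $L$. Finitely many Lagrangians whose summands span quantum cohomology determine the whole theory.
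\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Kontsevich \cite{Kon95} proposed that the Fukaya category of a closed symplectic manifold $(X,\omega)$ determines its Gromov--Witten invariants. Costello \cite{Cos07} turned this proposal into a programme. A cyclic $A_\infty$ algebra generates a field theory on moduli spaces of smooth surfaces whose closed sector is its Hochschild complex; see also \cite{KS09,WW16,BSZ25}. One then wants to compare this theory with one built from pseudo-holomorphic curves. Passing to nodal curves requires a trivialisation of the circle action \cite{Des22}, and such a choice leads to the numerical invariants of \cite{Cos09,CT24}. In genus zero, the comparison was made for Calabi--Yau manifolds in \cite{GPS15}, under assumptions on the Fukaya category.

Hirschi and Hugtenburg \cite{HH25,HH26} recently supplied the geometric theory. Their main theorem attaches to a weakly unobstructed, relatively spin Lagrangian $L$ an open-closed Deligne--Mumford field theory $\scF_L$. This is an $A_\infty$ functor on chains of moduli spaces of bordered curves which contains both the Fukaya algebra of $L$ and the Gromov--Witten theory of $X$. They leave open whether the former determines the latter.

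The closest work on this question known to us is by Deshmukh \cite{Des26}. He has announced a field theory associated to a smooth proper Calabi--Yau category with a splitting of its Hodge filtration, together with a universal property that compares it with a suitable geometric theory. We know this work only from lecture abstracts. It should overlap with Theorem~\ref{int:unique} below, and hence with its use in Theorem~\ref{int:main}, and we claim no priority there. The abstracts do not mention results like Theorem~\ref{int:split} or Corollary~\ref{int:several}.

\subsection{Main results}
We work with the following strict notion, made precise in \S\ref{subsec:forms}. Throughout, every boundary circle carries at least one marked point.

\begin{definition}
Let $A$ and $V$ be finite-dimensional $\bZ/2$-graded vector spaces with nondegenerate pairings. A \emph{strict theory} assigns to each moduli space of stable bordered curves a closed differential form, which takes an input from $A$ at each boundary marked point and from $V$ at each interior one. Its restriction to a nodal stratum is the contraction of the forms of the components.
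\end{definition}

\noindent
Discs make $A$ a cyclic $A_\infty$ algebra. Discs with one interior marked point define the \emph{cyclic open-closed map} $p\colon HC_*(A)\to V$, whose composite with $HH_*(A)\to HC_*(A)$ is the open-closed map $\OC$. We call $(A,V,p)$ the \emph{disc datum}. Closed curves define a cohomological field theory (CohFT) on $V$.

A \emph{brane} is a closed embedded Lagrangian with a relative spin structure, a character of its first homology and a weak bounding cochain. We write $\GW_X$ for the Gromov--Witten CohFT over the Novikov field $\Lambda$, with the signs given by the background class.

\begin{intthm}\label{int:main}
Let $L$ be a brane in a closed symplectic manifold $X$.
\begin{enumerate}[a),leftmargin=20pt]
\item $\scF_L$ has a strict model $\Theta_L$ on $HF^*(L)$ and $H^*(X;\Lambda)$. Its algebra $A_L$ is a cyclic minimal model of the Fukaya algebra of $L$, and its CohFT is $\GW_X$.
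\item If $\OC$ is an isomorphism, then $\Theta_L$ is, up to homotopy, the only strict theory with its disc datum. In particular, $A_L$ and $p_L$ determine the Gromov--Witten classes of $X$ in all genera.
\item Under the same hypothesis, $A_L$ alone determines $\GW_X$ up to isometry and the action of Givental's group of $R$-matrices.
\end{enumerate}
\end{intthm}

\noindent
One brane is expected to see at most one eigenvalue of quantum multiplication by $c_1$, so the hypothesis of b) is too strong even for $\bC P^1$. Our second result removes the surjectivity assumption. Call $L$ \emph{perfect} if $\OC$ is injective and the Poincar\'e pairing is nondegenerate on its image $V_L$. This holds whenever $\OC$ is an isomorphism onto an idempotent summand of quantum cohomology. By Proposition~\ref{prop:annuli}, it is a property of $A_L$ alone.

\begin{intthm}\label{int:split}
Let $L$ be a perfect brane. There are an $R$-matrix $R_L$ and a CohFT $Z_L$ on $V_L$, both constructed from the disc datum of $L$, such that
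\[
R_L\cdot\GW_X\;=\;Z_L\oplus Z'
\]
for some CohFT $Z'$ on $V_L^\perp$.
\end{intthm}

\noindent
The matrix $R_L$ is given by~\eqref{eq:R}. No semisimplicity is assumed; in the semisimple case, decompositions of this kind follow from Teleman's classification \cite{Tel12}.

\begin{intcor}\label{int:several}
Let $L_1,\dots,L_m$ be perfect branes with the same background class. If the spaces $V_{L_i}$ span $H^*(X;\Lambda)$, then their disc data determine $\GW_X$ in all genera.
\end{intcor}

\noindent
The Lagrangians may intersect, and no field theory with several boundary conditions is needed. These results rest on a statement that involves no symplectic geometry. We call a disc datum \emph{admissible} if it extends to moduli spaces of annuli, which is a cyclic form of the Cardy relation.

\begin{intthm}[Theorem~\ref{thm:unique}]\label{int:unique}
An admissible disc datum for which $\OC$ is an isomorphism extends to a strict theory, and the extension is unique up to homotopy.
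\end{intthm}

\subsection{Applications and limitations}
Corollary~\ref{int:several} proves Kontsevich's proposal for the manifolds it covers, with the cyclic open-closed map as the trivialisation of the circle action. Its hypothesis is modelled on the generation results of \cite{AFOOO26}, which apply for instance to all compact toric manifolds. Those results use other foundations, and we do not compare the two. Remark~\ref{rem:sharp} shows that the axioms of a field theory determine nothing beyond Theorem~\ref{int:split}.

Theorems~\ref{int:main} and~\ref{int:split} and Corollary~\ref{int:several} use the construction of \cite{HH26} as input; \S\ref{subsec:input} lists what is needed. We fall short of the full conjecture in three respects.
\begin{enumerate}[1),leftmargin=20pt]
\item We do not treat Lagrangians that generate a summand only jointly, since \cite{HH26} allows one boundary condition.
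\item We do not compare our CohFT with the numerical invariants of \cite{Cos09,CT24}.
\item In view of \cite{Shk13}, we expect $L$ to be perfect whenever $A_L$ is homologically smooth. We do not prove this.
\end{enumerate}

\subsection{Outline of the argument}
Call the interior marked points and the boundary circles of a curve its \emph{ends}. We construct and compare theories by induction on $3g+n$, where $n$ is the number of ends. Each step is an affine problem. Its linear part is the compactly supported cohomology of a moduli space in which an end can open from a puncture into a circle. A puncture contributes $V$, a circle contributes $HH_*(A)$, and the passage between them is $\OC$. If $\OC$ is invertible, the coefficients form a local system, and the cohomology vanishes because the length of the circle ranges over $[0,\infty)$. If $\OC$ is an isomorphism onto a summand, we first apply a chain-level Givental transformation. Only closed curves labelled by the complementary summand then survive.

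In \S\ref{sec:theories} we set up the obstruction theory and treat discs, annuli and the Givental action. The abstract results are proved in \S\ref{sec:reconstruction} and applied to $\scF_L$ in \S\ref{sec:lagrangian}. The vanishing argument is in Appendix~\ref{app}.

\section{Strict open-closed theories}\label{sec:theories}
\noindent
Until \S\ref{sec:lagrangian}, $\Lambda$ is any field containing $\bR$. Vector spaces and complexes are $\bZ/2$-graded and obey the Koszul sign rule. Differential forms have coefficients in $\Lambda$. We fix $r\in\bZ/2$, which will be the parity of $\dim L$.

\subsection{Forms on moduli spaces of curves}\label{subsec:forms}
A \emph{type} $\tau$ consists of a genus $g$, a set of $k$ interior labels, and $h$ nonempty cyclically ordered sets of boundary labels, with $l$ boundary labels in total. We only consider stable types with $n=k+h\ge1$. A \emph{plain disc} has $(g,h,k)=(0,1,0)$, a \emph{marked disc} has $(0,1,1)$, and an \emph{annulus} has $(0,2,0)$.

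Let $\Mbar_\tau$ be the compact orbifold with corners of stable curves of type $\tau$ \cite{Liu20}, and let $\cM_\tau$ be the locus of smooth curves. Because each circle carries a marked point, a shrinking circle produces a disc attached at an interior node. A chart of $\Mbar_\tau$ is a product of a Euclidean space, a factor $[0,\infty)$ for each boundary node, and a factor $\bC$ for each interior node. The \emph{branches} of the nodal locus are the subspaces on which one of these factors vanishes. A stable graph $\Gamma$ has a clutching map $\xi_\Gamma$ from $\Mbar_\Gamma=\prod_v\Mbar_{\tau_v}$ to $\Mbar_\tau$. Write $\Omega^*_0(\Mbar_\tau)$ for the forms whose pullback to each branch is zero.

\begin{lemma}\label{lem:extension}
Forms on the branches that agree on their intersections extend to $\Mbar_\tau$. The complex $\Omega^*_0(\Mbar_\tau)$ computes $H^*_c(\cM_\tau)$.
\end{lemma}

\begin{proof}
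In a chart, let $\alpha_S$ be the given form on the intersection of a nonempty set $S$ of branches, and let $\mathrm{pr}_S$ be the coordinate projection to it. Then $\sum_S(-1)^{|S|+1}\mathrm{pr}_S^*\alpha_S$ is an extension. Now average and patch with a partition of unity. The radial homotopy of a chart preserves the branches. Hence the sheaves $\Omega^*_0$ form a soft resolution of the extension by zero of the constant sheaf on $\cM_\tau$.
\end{proof}

\noindent
We use this lemma for other spaces with charts of the same kind as well.

Let $V$ and $A$ be finite-dimensional with nondegenerate graded symmetric pairings. The pairing $\eta$ of $V$ is even and that of $A$ has parity $r$. Let $\fo_\tau$ be the orientation line of the index of $\bar\partial$ on the trivial bundle pair $(\bC,\bR)$, placed in the degree of that index, and set
\[
E_\tau=\fo_\tau^{\otimes r}\otimes\Hom(V^{\otimes k}\otimes A^{\otimes l},\Lambda).
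\]
The inverse pairings and the gluing isomorphisms for index lines give associative contractions $c_\Gamma\colon\bigotimes_vE_{\tau_v}\to E_\tau$. This is the usual twisting of \cite{Cos07}. Degenerating each circle to a disc identifies $\fo_\tau$ with a tensor product of one odd line per circle.

\begin{definition}
A \emph{(strict) theory} is a family of closed forms $\Theta_\tau\in\Omega^*(\Mbar_\tau)\otimes E_\tau$ of even total degree, invariant under isomorphisms of types, such that
\begin{equation}\label{eq:factor}
\xi_\Gamma^*\Theta_\tau=c_\Gamma\bigl(\boxtimes_v\Theta_{\tau_v}\bigr)
\end{equation}
for all $\Gamma$. A \emph{homotopy} is such a family with coefficients in $\Lambda[t,dt]$. Its endpoints are its values at $t=0,1$, and \emph{homotopic} refers to the equivalence relation this generates.
\end{definition}

\noindent
It suffices to impose~\eqref{eq:factor} for graphs with one edge. The classes $Z_{g,n}=[\Theta_\tau]$ of the types with $h=0$ form a CohFT, which is a homotopy invariant. Our CohFTs have $n\ge1$ and are not required to have a unit. A theory with $A=0$ is called \emph{closed}.

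\subsection{Obstruction theory}
We will use the same inductive argument in several settings, so we isolate it. It is a standard argument of Goldman--Millson type.

\begin{definition}
A \emph{tower} consists of a well-ordered set of indices $i$, complexes $\cK_i\subset\widetilde\cK_i$, and a recursive rule of the following kind. A partial solution $x_{<i}$ determines a coset $X_i(x_{<i})$ of $\cK_i^{\mathrm{ev}}$ in $\widetilde\cK_i^{\mathrm{ev}}$ with $dX_i(x_{<i})\subset\cK_i$. The solution is continued by choosing a closed element $x_i$ of this coset.

The rule is also given over $\Lambda[t,dt]$, compatibly with constants and with evaluation at $t=0,1$. Solutions over $\Lambda[t,dt]$ are homotopies. If $\widetilde\cK_i$ is a product over types, $\Lambda[t,dt]$ is adjoined factor by factor.

A \emph{morphism} of towers is a family of maps $\phi_i\colon\widetilde\cK_i\to\widetilde\cK'_i$ that respect the cosets, each of which is the sum of a fixed cocycle and a chain map taking $\cK_i$ to $\cK_i'$.
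\end{definition}

\noindent
Theories are the solutions of a tower. Its indices are the isomorphism classes of types, in any order in which the vertices of a nontrivial graph precede its total type. The coset $X_\tau$ consists of the invariant even forms satisfying~\eqref{eq:factor}, and it is nonempty by Lemma~\ref{lem:extension}. The complex $\cK_\tau$ is the invariant part of $\Omega^*_0(\Mbar_\tau)\otimes E_\tau$. We can also start a tower after a fixed partial solution, on which homotopies are then constant.

\begin{lemma}\label{lem:tower}
\begin{enumerate}[a),leftmargin=20pt]
\item Let $y$ be a solution. A homotopy on an initial segment that ends at $y$ extends to a homotopy that ends at $y$.
\item If a morphism $\phi$ induces quasi-isomorphisms $\cK_i\to\cK_i'$, then every solution $y$ of its target is homotopic to the image of a solution of its source.
\item If all $\cK_i$ are acyclic, then a solution exists and is unique up to homotopy.
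\end{enumerate}
\end{lemma}

\begin{proof}
For a), choose $H_i\in X_i(H_{<i})$ with $H_i(1)=y_i$. Then $dH_i$ is a cocycle in the acyclic complex of elements of $\cK_i[t,dt]$ that vanish at $t=1$. Subtract a primitive.

For b), suppose that $H_{<i}$ joins $\phi(x_{<i})$ to $y_{<i}$, and choose $H_i$ as in a). Take any $x_i\in X_i(x_{<i})$. The element $\phi(x_i)-H_i(0)$ lies in $\cK_i'$, and its differential is the image of $dx_i$. Thus $dx_i$ is exact in $\cK_i$, and we may assume that $x_i$ is closed. After adding a cocycle to $x_i$, we have $\phi(x_i)-H_i(0)=dc$ with $c\in\cK_i'$. Replace $H_i$ by $H_i+d((1-t)c)$.

For c), acyclicity lets us correct any element of $X_i$ to a closed one. A solution defines a morphism from the zero tower, so uniqueness follows from b).
\end{proof}

\subsection{Discs}
The moduli spaces of plain discs are associahedra, and the spaces $W_l$ of marked discs with $l$ boundary points are cyclohedra. By Stokes' formula, the integrals of a theory over the former are the tensors of a minimal cyclic $A_\infty$ structure on $A$. Its integrals over the latter form a $V$-valued cocycle on the Connes complex of $A$, once we use $\eta$ to turn the interior input into an output. These are the standard descriptions; see \cite{Cos07,Gan23}.

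We write $HC_*(A)$ for the homology of the Connes complex and $HH_*(A)$ for that of the two-column complex built from $b$, $b'$ and $1-t$. For cohomologically unital $A$ these are the usual groups; cf.\ \cite{Lod98}. Both are graded so that the cocycle above is even.

\begin{definition}
A \emph{disc datum} $(A,V,p)$ consists of a finite-dimensional minimal cyclic $A_\infty$ algebra $A$, a space $(V,\eta)$ as above, and an even map $p\colon HC_*(A)\to V$. An isomorphism of disc data is a cyclic $A_\infty$ isomorphism and an isometry that intertwine the maps $p$. We write $\OC$ for the composite of $p$ with $HH_*(A)\to HC_*(A)$.
\end{definition}

\begin{lemma}\label{lem:discs}
Every disc datum is represented by forms on plain and marked discs. Two systems of forms with isomorphic data are homotopic after a linear change of coordinates.
\end{lemma}

\begin{proof}
Replacing forms by cellular cochains on these polytopes gives a second tower. Its solutions are the pairs of a cyclic $A_\infty$ structure and a cocycle on the Connes complex. Integration is a morphism of towers, and it is a surjective quasi-isomorphism on each $\cK_\tau$ because $\cM_\tau$ is an open ball.

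It follows that solutions of the second tower lift, and that its homotopies lift with prescribed endpoints. Indeed, surjectivity provides an element of $X_\tau$ with the required integral and endpoints. Its differential lies in the acyclic complex of elements with zero integral and zero endpoints, so it can be corrected.

It remains to produce algebraic homotopies. A cyclic $A_\infty$ isomorphism whose linear term is the identity has the form $\exp(\zeta)$ for a cyclic coderivation $\zeta$. Transporting the structure and the cocycle along $\exp(t\zeta)$ gives a homotopy, polynomial in each arity, whose $dt$-component is $\pm\zeta$. This is a pseudo-isotopy in the sense of \cite{Fuk10}. Finally, cohomologous cocycles $p$ and $p+dq$ are joined by $p+d(tq)$.
\end{proof}

Now fix the forms on plain discs. Let $S_l\to W_l$ be the circle bundle of tangent directions at the interior point. Equivalently, $S_l$ is the compactified configuration space of $l$ cyclically ordered points on a fixed circle.

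For $Y=W$ or $S$, let $\cC(Y)$ be the complex of cyclically invariant families
\[
\alpha_l\in\Omega^*(Y_l)\otimes\fo^{\otimes r}\otimes(A^*)^{\otimes l},\qquad l\ge1,
\]
with the following \emph{bubbling condition}. On a face where a plain disc bubbles off, $\alpha_l$ restricts to the contraction of the appropriate $\alpha_{l'}$ with the form of that disc. The complexes $\cC(Y\times Y')$, and so on, are defined in the same way. All of them are complete for the filtration by the number of boundary points. By Lemma~\ref{lem:extension}, the graded pieces compute the compactly supported cohomology of the open strata. We can therefore test quasi-isomorphisms on these strata.

In particular, integration over $W_l$ is a quasi-isomorphism from $\cC(W)$ to the dual of the Connes complex. The open stratum of $S_l$ is a union of cells, on which the direction points either at a marked point or between two consecutive ones. Integration over their closures is a quasi-isomorphism from $\cC(S)$ to the dual of the two-column complex. The pullback $\cC(W)\to\cC(S)$ is dual to $HH_*(A)\to HC_*(A)$. Likewise, products of these spaces compute the duals of tensor products. The forms of a theory on marked discs constitute an even cocycle
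\[
\hat p\in\cC(W)\otimes V
\]
that represents $p$. Its pullback to $\cC(S)\otimes V$ represents $\OC$.

By induction and Lemma~\ref{lem:extension}, choose Hermitian metrics and connections on the cotangent lines at all interior marked points, compatibly with clutching. On marked discs we take the metric given by the unit disc. Let $\psi_i$ be the Chern forms, and let $u$ act on $\cC(W)$ as multiplication by $-\psi$. Since $\psi^j$ vanishes on $W_l$ for large $j$, this makes $\cC(W)$ a $\Lambda[[u]]$-module. The connection form on $S_l$ gives a map from the cone of $u$ to $\cC(S)$. It is a quasi-isomorphism by the Gysin sequence on each open stratum.

\begin{lemma}\label{lem:free}
If $\OC$ is an isomorphism, then the maps
\[
V^*[[u]]\to\cC(W),\qquad (V\otimes V)^*[[u,v]]\to\cC(W\times W)
\]
given by evaluation on $\hat p$ and on $\hat p\boxtimes\hat p$ are quasi-isomorphisms.
\end{lemma}

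\begin{proof}
On the cones of $u$, the first map induces the dual of $\OC$. Hence $u$ acts invertibly on the cohomology of the cone of that map. Given a cocycle $x_0$ in this cone, we find cocycles $x_j$ and elements $y_j$ with $x_j=ux_{j+1}+dy_j$. Then $x_0=d\sum_ju^jy_j$, which proves the first claim.

Dually, the classes $u^j\hat p$ define an isomorphism $HC_*(A)\to\bigoplus_{j\ge0}V$. Taking its tensor square and dualising gives the second claim.
\end{proof}

\subsection{Annuli}
An annulus has three kinds of degeneration with one node. A plain disc can bubble off. An interior node can separate the two circles, which gives the locus $W_l\times W_{l'}$. Finally, a boundary node can join the two circles; we call this the \emph{ring locus}. The last two loci are disjoint, and the normalisation of a ring consists of plain discs.

Order the two circles. Let $\cB$ be the complex of families of forms on annuli that satisfy the bubbling condition and vanish on the ring locus. Restriction gives an exact sequence
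\begin{equation}\label{eq:annuli}
0\to\cK_\ann\to\cB\to\cC(W\times W)\to0,
\end{equation}
which defines $\cK_\ann$. Let $\delta$ be its connecting map. The forms of a theory are invariant under exchanging the circles, and they restrict to $\eta(\hat p\boxtimes\hat p)$ on $W\times W$.

\begin{lemma}\label{lem:thom}
The image of $H^*(\cB)$ in $H^*(\cC(W\times W))$ consists of the multiples of $u+v$. If $\OC$ is an isomorphism, then $\delta$ is surjective.
\end{lemma}

\begin{proof}
Plumb two marked discs by $zw=q$ with $|q|<1$, using their standard coordinates. This identifies the complement of the ring locus with the open unit disc bundle of the tensor product of the two tangent lines, compatibly with bubbling. Multiplication by the Thom form of this bundle is a map $\cC(W\times W)\to\cB$. It is a quasi-isomorphism by the Thom isomorphism on open strata. Its composite with restriction is multiplication by $u+v$. If $\OC$ is an isomorphism, this is injective on cohomology by Lemma~\ref{lem:free}, so $\delta$ is surjective.
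\end{proof}

\begin{definition}
A disc datum is \emph{admissible} if forms representing it extend to annuli. It is \emph{perfect} if the form $\eta(\OC(\cdot),\OC(\cdot))$ on $HH_*(A)$ is nondegenerate, and \emph{complete} if $\OC$ is an isomorphism.
\end{definition}

\noindent
Admissibility does not depend on the representing forms, by Lemmas~\ref{lem:discs} and~\ref{lem:tower}a). An \emph{$R$-matrix} is an even element $R\in1+u\End(V)[[u]]$ with $\eta(R(u)a,R(-u)b)=\eta(a,b)$.

\begin{proposition}\label{prop:annuli}
\begin{enumerate}[a),leftmargin=20pt]
\item For an admissible datum, the form $\eta(\OC(\cdot),\OC(\cdot))$ depends only on $A$.
\item Two complete admissible data with the same $A$ differ by an isometry and a substitution $p\mapsto R(u)p$, for an $R$-matrix $R$.
\item Any two extensions to annuli of given forms representing a complete datum are homotopic, through a homotopy that may vary on marked discs.
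\end{enumerate}
\end{proposition}

\begin{proof}
Represent two admissible data $(A,V,p)$ and $(A,V',p')$ using the same forms on plain discs. The difference of their annulus forms is a cocycle in $\cB$. By Lemma~\ref{lem:thom}, the class of $\eta'(\hat p'\boxtimes\hat p')-\eta(\hat p\boxtimes\hat p)$ is a multiple of $u+v$. It therefore pulls back to zero on $S\times S$, which proves a).

In the complete case, identify $V$ and $V'$ through the open-closed maps. Lemma~\ref{lem:free} gives $p'=R(u)p$ with $R(0)=1$. It also shows that $\eta'(R(u)a,R(v)b)-\eta(a,b)$ is divisible by $u+v$. Setting $v=-u$ proves b).

For c), let $\Theta_\ann$ and $\Theta_\ann+c$ be the two extensions, so that $c$ is a symmetric even cocycle in $\cK_\ann$. Every element of $(V\otimes V)^*[[u,v]]$ is congruent modulo $u+v$ to one that does not involve $v$. By Lemmas~\ref{lem:free} and~\ref{lem:thom}, we thus have $[c]=2\delta[\eta(q\boxtimes\hat p)]$ for an odd cocycle $q\in\cC(W)\otimes V$. Symmetrising gives
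\[
[c]=\delta[\beta],\qquad\beta=\eta(q\boxtimes\hat p)+\eta(\hat p\boxtimes q).
\]
Hence $\beta$ has a symmetric lift $e\in\cB$ with $de=c$. Take $\hat p+dt\,q$ on marked discs and $\Theta_\ann+d(te)$ on annuli, and keep the forms on plain discs constant. These forms are closed and satisfy~\eqref{eq:factor}. They define the required homotopy.
\end{proof}

\subsection{The Givental action}
For an $R$-matrix $R$, set
\[
\Delta(x,y)=\frac{\eta^{-1}-(R^{-1}(x)\otimes R^{-1}(y))\,\eta^{-1}}{x+y}\;\in\;(V\otimes V)[[x,y]].
\]
Givental's action on a CohFT $Z$ is given by
\begin{equation}\label{eq:givental}
(R\cdot Z)_{g,n}=\sum_\Gamma\frac{1}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Bigl(\boxtimes_vZ_{g_v,n_v}\Bigr),
\end{equation}
where $R^{-1}(\psi_i)$ is applied to the input at each leg and $\Delta(\psi',\psi'')$ is inserted at each edge. This is a group action \cite{Giv01,Tel12}, \cite[\S2]{PPZ15}. We do not include a translation.

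For closed theories, homotopical versions of this action appear in \cite{DSVV20}. We need one that keeps track of discs. The construction below uses outer collars as in \cite[\S3.1]{HH26}, with discs in place of intervals; compare the Feynman compactification of \cite{Tu21}.

\begin{proposition}\label{prop:givental}
Let $\Theta$ be a theory with CohFT $Z$, and let $R$ be an $R$-matrix. There is a theory $R\Theta$ that agrees with $\Theta$ on plain discs, is given by $R(u)\hat p$ on marked discs, and has CohFT $R\cdot Z$.
\end{proposition}

\begin{proof}
\emph{Collared theories.} Let $\Mhat_\tau$ be the real oriented blow-up of $\Mbar_\tau$ along the branches with an interior node. Let $\Gamma$ be a graph with only interior edges. Each edge $e$ has a Hermitian line bundle $N_e$, the tensor product of its two tangent lines. Let $D_\Gamma\to\prod_v\Mhat_{\tau_v}$ be the bundle of closed unit polydiscs in $\bigoplus_eN_e$, with fibre coordinates $z_e$. The face $\{|z_e|=1\}$ of $D_\Gamma$ is identified with a blow-up face of $D_{\Gamma/e}$.

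A \emph{collared form} is an invariant family $\alpha_\Gamma\in\Omega^*(D_\Gamma)\otimes E_\tau$ whose pullbacks agree along these faces. A \emph{collared theory} consists of closed even collared forms that satisfy~\eqref{eq:factor} along the loci $\{z_e=0\}$ and along the faces with a boundary node.

Collared theories are the solutions of a tower, with complexes $\cK_\tau^+$ say. To see that its cosets are nonempty, construct $\alpha_\Gamma$ by descending induction on the number of edges. At each step, Lemma~\ref{lem:extension} extends the forms already prescribed on the loci $\{z_e=0\}$, on the faces with a boundary node, and on the blow-up faces.

Pulling back along $D_\Gamma\to\Mbar_\Gamma\to\Mbar_\tau$ is a morphism from the tower of theories to this one. Filter $\cK_\tau^+$ by the number of edges. The graded piece of $\Gamma$ consists of the forms on $D_\Gamma$ that vanish on the three kinds of loci just listed. If $\Gamma$ has an edge $e$, the homotopy $z_e\mapsto sz_e$ shows that this piece is acyclic. The remaining piece computes the invariant part of $H^*_c(\cM_\tau)\otimes E_\tau$. Thus $\cK_\tau\to\cK_\tau^+$ is a quasi-isomorphism.

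\emph{The action.} Let $\nu_e$ be the Thom form of $N_e$ obtained from its connection and a fixed radial cut-off function. It vanishes near $|z_e|=1$ and pulls back to $-\psi'-\psi''$ on the zero section. Define $\alpha_\Gamma$ by contracting $\boxtimes_v\Theta_{\tau_v}$ with
\[
\kappa_e=\eta^{-1}+\nu_e\,\Delta(\psi',\psi'')
\]
at each edge and applying $R^{-1}(\psi_i)$ at each interior leg.

On $\{|z_e|=1\}$ we have $\kappa_e=\eta^{-1}$, so $\alpha$ is a collared form by~\eqref{eq:factor}. On $\{z_e=0\}$ we have $\kappa_e=(R^{-1}(\psi')\otimes R^{-1}(\psi''))\eta^{-1}$, so $\alpha$ factorises there. It factorises along boundary nodes because $\Theta$ does. Hence $\alpha$ is a collared theory.

Plain and marked discs have no interior nodes, so the two towers agree on them. The adjoint of $R^{-1}(\psi)$ is $R(-\psi)=R(u)$, so $\alpha$ has the asserted values on these types. Start both towers after them. Lemma~\ref{lem:tower}b) gives a theory $R\Theta$ with these values whose pullback is homotopic to $\alpha$.

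\emph{The CohFT.} For a closed form $\beta$ on $\Mbar_{g,n}$, consider the functional
\[
\alpha\longmapsto\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{D_\Gamma}\alpha_\Gamma\wedge\beta
\]
on collared forms. It vanishes on exact ones, since the boundary terms cancel in pairs. On the pullback of $R\Theta$ only the trivial graph contributes, and we obtain $\int R\Theta\wedge\beta$. On $\alpha$, integration over the polydiscs selects the term $\nu_e\Delta$ at each edge, and we obtain $\int(R\cdot Z)\wedge\beta$. Poincar\'e duality completes the proof.
\end{proof}

\section{Reconstruction from discs}\label{sec:reconstruction}

\subsection{The linearised problem}
Define the \emph{weight} of a type to be $w=3g+n-1$. Plain discs have weight $0$, while marked discs and annuli have weight $1$. All other types have $2g-2+n>0$ and $w\ge2$. Consider a graph of weight $w$ with one edge.
\begin{itemize}[leftmargin=20pt]
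\item If the edge is nonseparating, its vertex has weight $w-1$ or $w-2$.
\item If it is a separating boundary edge, the weights of the vertices add up to $w$.
\item If it is a separating interior edge, they are positive and add up to $w+1$.
\end{itemize}
For $w\ge2$, both vertices therefore have weight less than $w$, except in two cases. Either a plain disc is attached at a boundary node, or a marked disc is attached at an interior node. We call these nodes \emph{inessential}. In both cases the other vertex has the same $(g,n)$ as the whole graph.

Fix the forms of weight at most $1$. We regard their extensions as the solutions of a tower indexed by the pairs $(g,n)$, ordered by weight. The coset $X_{g,n}$ consists of the even families, indexed by all types with the given $(g,n)$, that satisfy~\eqref{eq:factor}. It is nonempty by Lemma~\ref{lem:extension} and induction on the number of boundary points. The complex $\cK_{g,n}$ consists of the invariant families $(\alpha_\tau)$ such that
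\begin{enumerate}[(K1),leftmargin=32pt]
\item on the branch of an inessential node, $\alpha_\tau$ is the contraction of the appropriate $\alpha_{\tau'}$ with the fixed form of the disc;
\item on every other branch, $\alpha_\tau$ vanishes.
\end{enumerate}
The following result is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:acyclic}
Let $V=V_1\oplus V_2$ be an orthogonal decomposition. Suppose that $\hat p$ takes values in $V_1$ and that $\OC\colon HH_*(A)\to V_1$ is an isomorphism. Then, for $n\ge1$ and $2g-2+n>0$, the inclusion
\[
\bigl(\Omega^*_0(\Mbar_{g,n})\otimes(V_2^*)^{\otimes n}\bigr)^{\Sigma_n}\longrightarrow\cK_{g,n}
\]
is a quasi-isomorphism. In particular, $\cK_{g,n}$ is acyclic if $V_2=0$.
\end{proposition}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:unique}
Every complete admissible datum $(A,V,p)$ is the datum of a theory, which is unique up to homotopy. Write $Z^{A,p}$ for its CohFT. Up to isometry, the CohFTs arising from a fixed $A$ form one orbit of the Givental group.
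\end{theorem}

\begin{proof}
Admissibility provides forms of weight at most $1$. They extend to a theory by Proposition~\ref{prop:acyclic} and Lemma~\ref{lem:tower}c).

Consider two theories with this datum. By Lemmas~\ref{lem:discs} and~\ref{lem:tower}a), we may assume after a homotopy that they agree on plain and marked discs. By Proposition~\ref{prop:annuli}c) and Lemma~\ref{lem:tower}a), we may assume that they agree on annuli too. They are then homotopic by Proposition~\ref{prop:acyclic} and Lemma~\ref{lem:tower}c).

Uniqueness and Proposition~\ref{prop:givental} give $Z^{A,R(u)p}=R\cdot Z^{A,p}$. The last assertion follows from Proposition~\ref{prop:annuli}b).
\end{proof}

\subsection{Splitting off a summand}
Let $(A,V,p)$ be perfect, and fix forms representing it. Let $V_1$ be the image of $\OC$ and set $V_2=V_1^\perp$, so that $V=V_1\oplus V_2$ and $p=(p_1,p_2)$. By Lemma~\ref{lem:free} applied to $p_1$, there is a unique even $G\in\Hom(V_1,V_2)[[u]]$ with $p_2=G(u)p_1$. Pulling back to $\cC(S)$ shows that $G(0)=0$. Let $G^\dagger(u)$ be the $\eta$-adjoint of $G(-u)$, and define
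\begin{equation}\label{eq:R}
R=\begin{pmatrix}(1+G^\dagger G)^{-1/2}&0\\0&(1+GG^\dagger)^{-1/2}\end{pmatrix}\begin{pmatrix}1&G^\dagger\\-G&1\end{pmatrix}.
\end{equation}
Multiplying out gives $RR^\dagger=1$, so $R$ is an $R$-matrix. Moreover,
\[
R(u)p=\bigl((1+G^\dagger G)^{1/2}p_1,\,0\bigr).
\]
Thus $(A,V_1,R(u)p)$ is a complete datum.

\begin{theorem}\label{thm:split}
Let $\Theta$ be a theory with perfect datum $(A,V,p)$ and CohFT $Z$. Then $(A,V_1,R(u)p)$ is admissible, and
\[
R\cdot Z=Z^{A,R(u)p}\oplus Z',
\]
where $Z'$ is the CohFT of a closed theory on $V_2$.
\end{theorem}

\begin{proof}
After a homotopy, $\Theta$ extends the chosen forms on discs. Form the theory $R\Theta$. The $V_2$-component of its cocycle on marked discs is exact, so a further homotopy removes it. Call the result $\Theta''$; its CohFT is $R\cdot Z$. The forms of $\Theta''$ of weight at most $1$ now only involve $A$ and $V_1$. This proves admissibility. By Proposition~\ref{prop:acyclic} and Lemma~\ref{lem:tower}c), they extend to a theory $\Theta^1$ on $(A,V_1)$, whose CohFT is $Z^{A,R(u)p}$.

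If $\Theta'$ is a closed theory on $V_2$, then $\Theta^1+\Theta'$ is a theory on $(A,V)$, because $V_1$ and $V_2$ are orthogonal. The assignment $\Theta'\mapsto\Theta^1+\Theta'$ is a morphism from the tower of closed theories on $V_2$ to the tower of extensions of the forms of weight at most $1$. On the complexes $\cK$ it is the quasi-isomorphism of Proposition~\ref{prop:acyclic}. By Lemma~\ref{lem:tower}b), $\Theta''$ is homotopic to $\Theta^1+\Theta'$ for some $\Theta'$.
\end{proof}

\begin{remark}\label{rem:sharp}
For every closed theory $\Theta'$ on $V_2$, the theory $R^{-1}(\Theta^1+\Theta')$ has datum $(A,V,p)$. So the datum puts no constraint on the complementary summand. Similarly, Theorem~\ref{thm:unique} shows that a whole Givental orbit occurs for the same $A$, so $p$ cannot be omitted.
\end{remark}

\section{The theory associated to a Lagrangian}\label{sec:lagrangian}

\subsection{The geometric input}\label{subsec:input}
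Let $\Lambda$ be the Novikov field over $\bC$ with variable $T$, and let $L$ be a brane with character $\rho\colon H_1(L;\bZ)\to\bC^\times$. We run the construction of \cite{HH26} with $Q^\beta$ replaced by $\rho(\partial\beta)T^{\omega(\beta)}$, and write $\scF=\scF_L$ for the resulting uncurved theory. The complex $\scF(k,l)$ consists of forms on $X^k\times L^l$, with the Floer differential. We use the following results of that paper.
\begin{enumerate}[(H1),leftmargin=32pt]
\item $\scF$ is a unital symmetric monoidal $A_\infty$ functor on the category of chains on moduli spaces of curves, twisted by a determinant line. Its monoidal maps are quasi-isomorphisms. It is a dg functor on stable chains, and its closed sector induces $\GW_X$ on homology \cite[Theorem~3.1, Corollary~3.2]{HH26}.
\item The monoidal map is the cross product of forms, up to the Koszul sign. It is associative and symmetric, and it commutes strictly with the operations of stable chains and of the pairings \cite[\S3.5, Remark~3.3]{HH26}.
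\item The chains are analytic chains on the spaces $[0,1]^{E(\Gamma)}\times\Mbar_\Gamma$. Forgetting the cubes is a quasi-isomorphism to chains on $\Mbar_\tau$ and is compatible with clutching \cite[\S3.1]{HH26}.
\end{enumerate}
We need one more strictness property. It is contained in their construction but is not part of their statement.

\begin{lemma}\label{lem:pairing}
Let $\sigma$ be a stable chain. Let $P$ be the pairing of two of its outgoing points, extended by identities. Then $\scF_{P\circ\sigma}=\scF_P\circ\scF_\sigma$.
\end{lemma}

\begin{proof}
All references are to \cite{HH26}. By (E1) in \S3.1, the chain $P\circ\sigma$ is $\sigma$ placed in the face $\{t_e=1\}$ of the new edge $e$. Over this face, the Kuranishi chart, its evaluation maps and its Thom form are those of the fibre product of the chart for $\sigma$ with the diagonal, by Theorem~3.15 and Proposition~3.16. The diagonal is the correspondence that defines $\scF_P$ in Definition~3.18.

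The correspondence of Lemma~3.19 for the pair $(P,\sigma)$ interpolates between these two descriptions. The remaining marked points keep their stabilisation, so it is a cylinder. As in the proof of Corollary~3.30, the homotopy $\scF^2_{P,\sigma}$ vanishes. The $A_\infty$ relation of Proposition~3.29 then gives the identity, including signs and multiplicities.

The deformation by the bounding cochain only adds incoming boundary points, to which the same argument applies. The deformation of the differential does not change these operations, by Remark~3.3.
\end{proof}

\subsection{A strict model}
Put $A=H^*(\scF(0,1))=HF^*(L)$ and $V=H^*(\scF(1,0))=H^*(X;\Lambda)$. On cohomology, $\scF$ is a strong monoidal functor on a category with pairings and copairings. Hence $A$ and $V$ are finite-dimensional and their pairings are nondegenerate.

Let $C(\tau)$ be the complex of real chains of type $\tau$ in the model of (H3), with all marked points outgoing. Let $E'_\tau$ be $\scF(k,l)$, twisted by the determinant line of (H1). Composing with pairings makes $C$ and $E'$ into dg modular operads \cite{GK98} indexed by our types. By (H2) and Lemma~\ref{lem:pairing}, $\scF$ gives a morphism $C\to E'$.

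Choose cocycles representing bases of $A$ and $V$, and take cross products. After turning outputs into inputs with the pairings, this gives a morphism $\iota\colon E\to E'$ of modular operads. Under this duality the determinant line becomes $\fo_\tau^{\otimes r}$. By (H1), $\iota$ is a quasi-isomorphism.

Choose a quasi-isomorphism $\cQ\to C$ from a dg modular operad that is free, as a graded modular operad, on generators $U(\tau)$. One constructs $\cQ$ by induction on $\tau$, factoring the map from the decomposable part of $\cQ(\tau)$ to $C(\tau)$ equivariantly through its mapping cylinder. By (H3), integrating a theory $\Theta$ gives a morphism $\int\Theta\colon\cQ\to E$.

\begin{proposition}\label{prop:model}
There is a theory $\Theta_L$ such that $\iota\circ\int\Theta_L$ is homotopic to the composite $\cQ\to C\to E'$. Its CohFT is $\GW_X$. Its disc datum is constructed from the operations of $\scF$ on plain and marked discs alone.
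\end{proposition}

\begin{proof}
Morphisms $\cQ\to E'$ are the solutions of a tower. Its coset $X_\tau$ consists of the equivariant maps with prescribed values on decomposables, and $\cK_\tau$ is the invariant part of $\Hom(U(\tau),E'_\tau)$. The assignment $\Theta\mapsto\iota\circ\int\Theta$ is a morphism of towers. To apply Lemma~\ref{lem:tower}b), we must show that integration
\begin{equation}\label{eq:generators}
\Omega^*_0(\Mbar_\tau)\to\Hom(U(\tau),\Lambda)
\end{equation}
is a quasi-isomorphism.

Filter $\cQ(\tau)$ by the number of edges, and filter $\Omega^*(\Mbar_\tau)$ by vanishing on the loci with at least $j$ nodes. Integration respects these finite filtrations. On the $j$th graded piece it is the sum, over graphs $\Gamma$ with $j$ edges, of the $\Aut\Gamma$-invariant parts of
\[
\Omega^*_0(\Mbar_\Gamma)\to\Hom\Bigl(\bigotimes_vU(\tau_v),\Lambda\Bigr).
\]
For $j\ge1$ this is a quasi-isomorphism by induction and the K\"unneth formula. The total map is one by de Rham's theorem. Hence so is the piece $j=0$, which is~\eqref{eq:generators}.

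Homotopic morphisms agree on homology, so the CohFT is $\GW_X$ by (H1). For the last claim, put the plain and marked discs first in the induction.
\end{proof}

\noindent
Write $(A_L,V,p_L)$ for the datum of $\Theta_L$. It comes from discs all of whose marked points are outgoing. The Fukaya algebra $\scA_L$ of \cite[Lemma~2.40]{HH26} uses discs with one outgoing point. The next lemma compares them.

\begin{lemma}\label{lem:fukaya}
The $A_\infty$ algebras $A_L$ and $\scA_L$ are quasi-isomorphic. Under this identification, $p_L$ is the map defined by marked discs with incoming boundary points and an outgoing interior point.
\end{lemma}

\begin{proof}
Consider a chain of plain or marked discs with a distinguished outgoing point, which is the interior point if there is one. The other points may be incoming or outgoing. Such a chain defines a multilinear operation on $\scF(0,1)$: insert an argument at each incoming point, and pair an argument with each other outgoing point. By (H1), (H2) and Lemma~\ref{lem:pairing}, clutching corresponds to composing these operations. All these chain complexes have the homology of a point. We can therefore choose fundamental chains inductively so that they satisfy the $A_\infty$ and cyclic cocycle relations, and we can extend partial choices.

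In this way we obtain an $A_\infty$ category with objects $0$ and $1$, all of whose morphism complexes are $\scF(0,1)$, together with a cyclic cocycle valued in $\scF(1,0)$. Arguments in $\hom(0,0)$ are inserted, and all others are paired. For $\hom(0,0)$ we use the chains defining $\scA_L$, and for $\hom(1,1)$ we use chains coming from $\cQ$. On cohomology, every composition is the product of $HF^*(L)$. The two objects are thus isomorphic, and both endomorphism algebras are quasi-equivalent to the category.

The homotopy of Proposition~\ref{prop:model} makes $\scF(0,1)[t,dt]$ an $A_\infty$ algebra. Evaluation at one endpoint is a quasi-isomorphism to $\hom(1,1)$. Evaluation at the other is a quasi-isomorphism to an algebra that contains $A_L$ as a quasi-isomorphic subalgebra. All these maps respect the cyclic cocycles.
\end{proof}

\begin{remark}
The cyclic structure in our theorems is always that of $A_L$. We do not claim that Lemma~\ref{lem:fukaya} identifies it with the cyclic structure of $\scA_L$.
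\end{remark}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{int:main} and~\ref{int:split}]
Part a) of Theorem~\ref{int:main} is Proposition~\ref{prop:model} together with Lemma~\ref{lem:fukaya}. The datum of $\Theta_L$ is admissible because it comes from a theory. Parts b) and c) therefore follow from Theorem~\ref{thm:unique}. Theorem~\ref{int:split} is Theorem~\ref{thm:split} applied to $\Theta_L$, with $Z_L=Z^{A_L,R_L(u)p_L}$.

The classes without marked points are determined as well. Indeed, $\GW_{g,1}(1)$ is the pullback of $\GW_{g,0}$, pullback along $\Mbar_{g,1}\to\Mbar_g$ is injective, and $1$ is the unit of the product defined by $\GW_{0,3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{int:several}]
Let $\pi_i$ be the orthogonal projection onto $V_{L_i}$. A superscript $(d)$ denotes the component in $H^d(\Mbar_{g,n})$. For $v_1\in V_{L_i}$ and arbitrary $v_2,\dots,v_n$, Theorem~\ref{int:split} gives
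\[
\GW^{(d)}_{g,n}(v_1,\dots,v_n)=Z^{(d)}_{L_i,g,n}(\pi_iv_1,\dots,\pi_iv_n)-(R_{L_i}\cdot\GW-\GW)^{(d)}_{g,n}(v_1,\dots,v_n).
\]
By~\eqref{eq:givental}, each term of $R_{L_i}\cdot\GW-\GW$ contains a $\psi$-class or an edge. The last expression therefore only involves components of $\GW$ of degree at most $d-2$. Since the spaces $V_{L_i}$ span $V$, this determines $\GW$ by induction on $d$.
\end{proof}

\appendix
\section{Opening a puncture}\label{app}
\noindent
We prove Proposition~\ref{prop:acyclic}. Taking $\Sigma_n$-invariants is exact, so we may number the ends. A type is then a tuple $\bl=(l_1,\dots,l_n)$ of numbers of boundary points, where $l_i=0$ stands for an interior marked point.

Since $\hat p$ takes values in $V_1$, conditions (K1) and (K2) split $\cK_{g,n}$ into summands $\cK^J$ indexed by subsets $J\subset\{1,\dots,n\}$. In $\cK^J$, the ends in $J$ are interior points with inputs in $V_2$. Each other end is a circle or an interior point with input in $V_1$. If $J$ contains all ends, $\cK^J$ is the subcomplex in the proposition. We fix $J$ with nonempty complement $J^c$ and show that $\cK^J$ is acyclic.

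Let $\cK_N$ be the quotient of $\cK^J$ that retains the types with $|\bl|=\sum l_i\le N$. By Lemma~\ref{lem:extension}, the maps $\cK_{N+1}\to\cK_N$ are surjective, and their inverse limit is $\cK^J$.

\subsection{A complex of sheaves}
Let $B$ be the moduli orbifold of smooth surfaces of genus $g$ with $n$ numbered ends and no boundary marked points. The ends in $J$ are punctures. The ends in $J^c$ are boundary circles that may collapse to punctures. Fenchel--Nielsen coordinates present $B$ as the quotient of
\[
\widetilde B\cong\bR^{6g-6+2n}\times[0,\infty)^{J^c}
\]
by the mapping class group; see \cite[\S4]{Liu20}. Sheaves on $B$ are equivariant sheaves on $\widetilde B$, and stalks are taken there. For $I\subset J^c$, let $B_I$ be the face on which exactly the ends in $I$ have positive length.

Let $U_\bl\subset\Mbar_\bl$ be the open set of curves that only lie on branches of inessential nodes. Such a curve consists of a smooth main component, of genus $g$ with $n$ ends, and trees of discs. Forgetting the trees and the boundary marked points gives $\pi_\bl\colon U_\bl\to B$. This map is proper, because it is the restriction of the stabilisation map between compact moduli spaces to the preimage of $B$.

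Define a complex of sheaves $\cF_N$ on $B$ as follows. A section over $O$ is an invariant family of forms $\alpha_\bl$ on $\pi_\bl^{-1}(O)$, for $|\bl|\le N$, that has the inputs prescribed by $J$ and satisfies (K1). By Lemma~\ref{lem:extension}, the map $\cF_N\to\cF_{N-1}$ is surjective. Its kernel $\cG_N$ is the sum, over $|\bl|=N$, of the direct images of the sheaves of invariant forms that vanish on all branches. These are c-soft, and hence so is $\cF_N$. Extension by zero is a quasi-isomorphism
\begin{equation}\label{eq:global}
\Gamma_c(B;\cF_N)\to\cK_N,
\end{equation}
since on graded pieces both sides compute the compactly supported cohomology of the spaces $\cM_\bl$.

If $\bl$ has support $I$, then $\pi_\bl$ maps $\cM_\bl$ onto $B_I$ as a fibre bundle. Its fibre is a product of configuration spaces of circles. By proper base change, the corresponding summand of $\cG_N$ has cohomology sheaves that are local systems of finite rank on $B_I$, extended by zero. Thus the cohomology sheaf $\cH(\cF_N)$ is a local system of finite rank on each face.

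For $b\in B_I$ and $\bl$ with support $I$, the fibre $\pi_\bl^{-1}(b)$ is $\prod_{i\in I}S_{l_i}$. Set
\[
\cC_I=\cC(S^I)\otimes\bigl(V_1^{\otimes J^c\setminus I}\otimes V_2^{\otimes J}\bigr)^*,
\]
and let $\cC_{I,N}$ be its truncation to at most $N$ boundary points. Restriction to these fibres is a chain map
\begin{equation}\label{eq:stalk}
(\cF_N)_b\to\cC_{I,N}.
\end{equation}
It is a quasi-isomorphism on graded pieces by the previous paragraph, and therefore a quasi-isomorphism. The spaces $H^*(\cC_{I,N})$ are finite-dimensional, so they satisfy the Mittag-Leffler condition. Their limit is
\[
H^*(\cC_I)=\bigl(HH_*(A)^{\otimes I}\otimes V_1^{\otimes J^c\setminus I}\otimes V_2^{\otimes J}\bigr)^*,
\]
which is finite-dimensional as well.

There are finitely many faces, so the image of $\cH(\cF_{N'})\to\cH(\cF_N)$ is independent of $N'$ once $N'$ is large. Call it $\cL_N$. It is a local system on each face. Its stalk on $B_I$ is the image of $H^*(\cC_I)$ in $H^*(\cC_{I,N})$. For large $N$, this image is isomorphic to $H^*(\cC_I)$ for every $I$.

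\subsection{Local constancy}

\begin{lemma}\label{lem:constant}
For large $N$, the sheaf $\cL_N$ is a local system on $B$.
\end{lemma}

\begin{proof}
Fix a point $b_0$ of the deepest face $B_\emptyset=\cM_{g,n}$. Choose local coordinates at the marked points over a neighbourhood of $b_0$ in $\cM_{g,n}$. Removing small coordinate discs gives a chart of $B$ near $b_0$, whose additional parameters are the radii.

For $\bl$ with support $I$, plumb marked discs into the ends in $I$. This identifies a neighbourhood of $\pi_\bl^{-1}(b_0)$ with a neighbourhood of the zero section in a sum of line bundles over an open subset of $\cM_{g,n}\times\prod_{i\in I}W_{l_i}$. Both claims follow from the usual plumbing charts for the doubled curves. Let $\mathrm{pr}_\bl$ be the projection to $\prod_{i\in I}W_{l_i}$. By properness, these finitely many projections are all defined over one neighbourhood $O$ of $b_0$. They are compatible with the bubbling of plain discs and with setting a plumbing parameter to zero.

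For $\varphi\in(V_1^{\otimes J^c}\otimes V_2^{\otimes J})^*$, define $\alpha^\varphi_\bl$ by inserting the $V_1$-valued form $\mathrm{pr}_\bl^*\hat p$ into the $i$th argument of $\varphi$ for each $i\in I$. The other arguments remain inputs. These forms are closed. They satisfy (K1) at boundary nodes because $\hat p$ satisfies the bubbling condition, and at interior nodes by construction. So $\alpha^\varphi$ is a cocycle in $\cF_N(O)$.

Over a point $b\in B_I\cap O$, the curve and the absolute values of the plumbing parameters are fixed, while their arguments vary. On this fibre, $\mathrm{pr}_\bl$ is the projection $\prod S_{l_i}\to\prod W_{l_i}$. Hence~\eqref{eq:stalk} sends the class of $\alpha^\varphi$ to the image of
\[
\varphi\circ(\OC^{\otimes I}\otimes\mathrm{id})\in H^*(\cC_I).
\]
Since $\OC$ is an isomorphism onto $V_1$, the sections $\alpha^\varphi$ trivialise $\cL_N$ over $O$.

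Finally, $\cL_N$ is locally constant along each face of $\widetilde B$. The maps from its stalks on one face to its stalks on an adjacent face are morphisms of local systems on a connected space. They are isomorphisms near $b_0$, which lies in the closure of every face, and so they are isomorphisms everywhere.
\end{proof}

\subsection{Vanishing}
Let $\cL$ be any local system on $B$. By Poincar\'e--Lefschetz duality, $H^*_c(B;\cL)$ is the homology of $(B,\partial B)$ with coefficients in $\cL$, twisted by the orientation sheaf. This is the equivariant homology of $(\widetilde B,\partial\widetilde B)$. Since $J^c$ is nonempty, both $\widetilde B$ and $\partial\widetilde B$ are contractible. Hence $H^*_c(B;\cL)=0$.

Regard $\cF_N$ as a $2$-periodic complex. By~\eqref{eq:global}, there is a spectral sequence
\[
H^a_c(B;\cH^b(\cF_N))\Longrightarrow H^{a+b}(\cK_N).
\]
It is concentrated in $0\le a\le\dim B$ and therefore converges. For large $N$ and $N'\gg N$, the map $\cH(\cF_{N'})\to\cH(\cF_N)$ factors through $\cL_N$. By Lemma~\ref{lem:constant}, it induces zero on these spectral sequences. A composite of $\dim B+1$ such maps induces zero on cohomology.

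Thus, for every $N$ there is $N''$ such that $H^*(\cK_{N''})\to H^*(\cK_N)$ vanishes. Both $\varprojlim$ and $\varprojlim^1$ of this system are zero, and the Milnor sequence shows that $\cK^J$ is acyclic. This proves Proposition~\ref{prop:acyclic}.\qed

\end{document}
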